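\documentclass[twoside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{theo}[intro]{Theorem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Singb}{\operatorname{Sing}_b}
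\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\title[Area-minimizing surfaces with smooth boundary]
{The topological types of area-minimizing surfaces with smooth boundary in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which connected surfaces occur as the regular set of an
area-minimizing current in $\R^n$, $n\ge4$, bounded by $k$ smooth Jordan
curves. They are the open orientable surfaces with at least $k$ ends, at most
$k$ of which have infinite genus. In particular, there is a smooth Jordan
curve in Euclidean $\R^4$ whose unique area-minimizing surface has infinite
genus. The same construction gives sets of genuine boundary singularities of
Hausdorff dimension one, which disproves a conjecture of De Lellis,
De Philippis, Hirsch and Massaccesi.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
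\tableofcontents

\section{Introduction}

Geometric measure theory solves the Plateau problem without prescribing the
topology of the solution. One is then left with the question of which
topologies actually occur, and of how the answer depends on the regularity of
the boundary.

In three dimensions this question is well understood. For the asymptotic
Plateau problem in $\h^3$, solved by Anderson \cite{And}, de Oliveira and
Soret \cite{OS} realized every finite orientable type by a stable minimal
surface. Mart\'in and White \cite{MW} then proved a conjecture of Ros by
realizing every open orientable surface as an area-minimizing one. They also
showed that the ideal boundary can be taken smooth away from one point. When
the topology is infinite that point cannot be removed, by the regularity
theorem of Hardt and Lin \cite{HL}. The picture for the classical problem in
$\R^3$ is similar. Fleming \cite{Fle} found a rectifiable curve whose solution
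has infinite genus, while Hardt and Simon \cite{HS} proved that smooth
curves bound only minimizers of finite topology.

In higher codimension the situation for smooth boundaries has been much less
clear. By the work of Almgren and Chang \cite{Alm,Cha,DSS}, a two-dimensional
minimizer has locally finite topology away from its boundary. By Allard's
theorem \cite{All}, the topology is finite if the curve lies on the boundary
of a uniformly convex body. White \cite{Wh} studied real analytic curves, for
which he conjectured that the topology is always finite; see \cite{DZ} for the
linearized problem. For general smooth curves, De Lellis, De Philippis, Hirsch
and Massaccesi \cite{DDHM} proved that regular boundary points are dense, and
they showed that singular points can accumulate at the boundary. Starting from
that example, De Lellis, De Philippis and Hirsch \cite{DDH} produced a smooth
curve bounding an embedded minimizer of infinite topology. To do so they had
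to perturb the Euclidean metric of $\R^4$. This leaves the following problem.

\begin{problem}
Can an area-minimizing surface with smooth boundary in Euclidean space have
infinite genus? More generally, which topological types occur?
\end{problem}

We answer both questions. Definitions are given in
Sections~\ref{sec:prelim} and~\ref{sec:min}.

\begin{theo}\label{thA}
Let $n\ge4$ and $k\ge1$. For a connected surface $S$ without boundary, the
following are equivalent.
\begin{enumerate}[\rm 1)]
\item $S$ is homeomorphic to the regular set of an area-minimizing integral
current in $\R^n$ bounded by $k$ disjoint smooth Jordan curves.
\item $S$ is orientable, it has at least $k$ ends, and at most $k$ of its ends
have infinite genus.
\end{enumerate}
Moreover, the current can be chosen to be the unique minimizer for its
boundary, and to be an embedded holomorphic curve in $\C^2\subset\R^n$ with no
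interior singular points.
\end{theo}

Thus a single smooth Jordan curve in $\R^4$ can bound a minimizer of infinite
genus, and uncountably many topological types occur in this way. For such a
curve no surface of finite genus has the least possible area
(Corollary~\ref{cor:douglas}).

Our main tool is a sewing principle at the boundary (Section~\ref{sec:sew}).
For one disk it reads as follows.

\begin{theo}[Sewing principle]\label{thB}
Let $f$ be holomorphic in the unit disk $\D$ and smooth on $\overline\D$.
Suppose that $f$ has at least one zero in $\D$, that all these zeros are
simple, and that $f=g^2$ on $\partial\D$ for a smooth function $g$. Let $V$ be
the Riemann surface obtained from the double cover $\{\eta^2=f(z)\}$ of $\D$
by attaching the exterior of $\D$ along the boundary arcs $\{\eta=g\ne0\}$.
Then $V$ is homeomorphic to a uniquely area-minimizing surface in $\R^4$
bounded by a smooth Jordan curve.
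\end{theo}

If $f$ vanishes to infinite order at a point of $\partial\D$, then it can have
a smooth square root on $\partial\D$ and still have infinitely many zeros in
$\D$. This is where the infinite genus comes from.

The principle also gives control of the boundary singular set. In \cite{DDHM},
singular boundary points are divided into those of \emph{crossing type}, where
a piece of the current with no boundary passes through a regular boundary
point of the rest, and the \emph{genuine} ones. It is conjectured there that
the genuine singular points of an $m$-dimensional minimizer form a set of
dimension at most $m-2$. This is false.

\begin{theo}\label{thC}
A closed set $K\subset\partial\D$ is the boundary singular set of a
holomorphic curve in $\C^2$ bounded by a smooth Jordan curve (under a smooth
parametrization of the Jordan curve) if and only if $K$ is a Carleson set. The
holomorphic curve can be chosen so that every point of $K$ is a genuine
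singularity. For every $m\ge2$ there is an $m$-dimensional area-minimizing
current in $\R^{m+2}$, with smooth boundary of multiplicity one, whose genuine
boundary singular set has Hausdorff dimension $m-1$.
\end{theo}

Finally, we find how close to analytic the boundary can be in these examples.
The threshold is the Gevrey class $G^2$.

\begin{theo}\label{thD}
For every $s>2$ there is a Jordan curve of class $G^s$ in $\R^4$ whose unique
area-minimizing surface is a holomorphic curve of infinite genus. A
holomorphic curve in $\C^2$ bounded by curves of class $G^2$ has finitely many
singular points and finite topology.
\end{theo}

The necessity statements in Theorems~\ref{thC} and~\ref{thD} concern
holomorphic curves only, so we do not settle White's conjecture. The
construction also does not apply in real hyperbolic space. The restriction in
Theorem~\ref{thA}, on the other hand, holds for all minimizers.

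Several ingredients are classical. Holomorphic functions that are flat at a
boundary point were used to build minimal surfaces by Gulliver \cite{Gul} and
in \cite{DDHM}. The description of a holomorphic curve by Cauchy integrals of
its boundary is due to Harvey and Lawson \cite{HaL}. The function theory that
we need goes back to Carleson \cite{Car}, Korenblum \cite{Kor}, and Taylor and
Williams \cite{TW}. The new step is to prescribe the discriminant of the
curve, so that continuing one of its two sheets across the boundary becomes a
linear problem.

\section{Preliminaries}\label{sec:prelim}

Throughout, ``smooth'' means $C^\infty$. We identify $\R^4$ with $\C^2$, with
coordinates $(z,w)$, and we regard it as a subspace of $\R^n$. The Riemann
sphere is $\Ch$, and $B(p,\delta)$ is an open disk in $\C$. The letters $c$
and $C$ denote positive constants.

\subsection{Ends}
An \emph{open surface} is a connected, noncompact surface without boundary.
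Its space of ends $\E(S)$ is compact, metrizable and totally disconnected. An
end is \emph{planar} if it has a neighborhood of genus zero, or equivalently
one of finite genus. Otherwise we say that the end \emph{has infinite genus}.
The set of such ends is denoted by $\E_\infty(S)$. It is empty exactly when
$S$ has finite genus.

\begin{theorem}[Ker\'ekj\'art\'o, Richards \cite{Ric}]\label{th:KR}
Two open orientable surfaces are homeomorphic if and only if they have the
same genus and their pairs $(\E,\E_\infty)$ are homeomorphic.
\end{theorem}

We shall use two standard facts.
\begin{enumerate}[(a)]
\item Let $F$ be a closed, totally disconnected subset of an open surface $Y$.
Then $Y\setminus F$ is an open surface of the same genus. Its space of ends is
$F\cup\E(Y)$, with the topology induced by the end compactification of $Y$,
and $\E_\infty(Y\setminus F)=\E_\infty(Y)$.
\item A double cover of a disk with $N\geq1$ branch points is connected. It has
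genus $(N-1)/2$ if $N$ is odd, and it has infinite genus if $N=\infty$.
\end{enumerate}

\subsection{Carleson sets}
\begin{definition}
A closed subset $K$ of a smooth closed curve is a \emph{Carleson set} if it is
empty or if $\log\dist(\cdot,K)$ is integrable on the curve.
\end{definition}

For nonempty $K$, this means that $K$ has measure zero and that the lengths
$\ell_i$ of its complementary arcs satisfy $\sum\ell_i\log(1/\ell_i)<\infty$.
Closed subsets of Carleson sets are Carleson sets, and the middle-thirds Cantor
set is one. Hence every compact, metrizable, totally disconnected space is
homeomorphic to a Carleson subset of the circle.

There are Carleson sets of Hausdorff dimension one. Indeed, remove middle
intervals so that the $j$th stage consists of $2^j$ equal intervals of total
length $(j+1)^{-3}$. The gaps created at this stage contribute $O(j^{-3})$ to
$\sum\ell_i\log(1/\ell_i)$. The natural probability measure $\mu$ on the
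resulting set satisfies $\mu(I)\le C_t|I|^t$ for every interval $I$ and every
$t<1$.

\section{Area-minimizing surfaces}\label{sec:min}

In this section we collect the regularity theorems that we need, and we prove
the implication 1)$\Rightarrow$2) of Theorem~\ref{thA}. Here $\Gamma$ is a
union of $k$ disjoint, oriented, smooth Jordan curves
$\Gamma_1,\dots,\Gamma_k$ in $\R^n$.

\begin{definition}
A compactly supported integral $2$-current $T$ with $\partial T=\cur\Gamma$ is
\emph{area-minimizing} if its mass $\mass(T)$ is least among all such
currents. Its \emph{regular set} $\Reg T$ is the set of points of
$\spt T\setminus\Gamma$ near which $\spt T$ is a smooth embedded surface. A
point of $\Gamma$ is \emph{regular} if it has a neighborhood in which $\spt T$
is contained in a smooth embedded surface. The other points of $\Gamma$ form
the \emph{boundary singular set} $\Singb T$.
\end{definition}

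\begin{theorem}[Interior Regularity Theorem \cite{Alm,Cha,DSS}]\label{th:int}
Let $T$ be an area-minimizing integral $2$-current with no boundary in an open
subset of $\R^n$. Then its singular points are isolated. Each of them has a
neighborhood in which $\Reg T$ is a disjoint union of finitely many punctured
disks.
\end{theorem}

\begin{theorem}[Boundary Regularity Theorem \cite{DDHM}]\label{th:bdry}
If $T$ is area-minimizing and $\partial T=\cur\Gamma$, then the regular points
are dense in $\Gamma$.
\end{theorem}

We also use two facts from \cite[4.1.20, 4.1.31]{Fed}. A flat $1$-chain whose
support has zero length vanishes. A flat $m$-dimensional cycle supported in a
connected $m$-manifold is a constant multiple of that manifold (the constancy
theorem).

\begin{theorem}\label{th:ends}
Let $T$ be area-minimizing with $\partial T=\cur\Gamma$, and suppose that
$M=\Reg T$ is connected. Then $M$ is orientable, and it has $k$ distinct ends
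$e_1,\dots,e_k$ such that all its other ends are planar.
\end{theorem}

\begin{proof}
By the constancy theorem, $T$ orients $M$ and has constant multiplicity on it.
Choose a regular point $q_j\in\Gamma_j$. Near $q_j$ the support lies in a
disk, which $\Gamma_j$ divides into two halves. The multiplicities of $T$ on
these halves are integers that differ by one. Their absolute values are
therefore different, so one of them is zero. Hence $\spt T$ is a half-disk
near $q_j$.

Let $N_\rho$ be the open $\rho$-neighborhood of $\Gamma$. We consider only
small $\rho$ for which $\partial N_\rho$ is transverse to $M$ and contains no
singular point. By Theorem~\ref{th:int}, $M\setminus N_\rho$ has finite
topology. Since $M\cap\partial N_\rho$ is compact, each end of $M$ has a
neighborhood that lies either in $M\setminus N_\rho$ or in a component of
$M\cap N_\rho$.

Let $C_j(\rho)$ be the component of $M\cap N_\rho$ that contains the points of
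$M$ near $q_j$. A path in $M$ tending to $q_j$ defines an end $e_j$, which
lies in $C_j(\rho)$ for every $\rho$. The ends $e_j$ are distinct, since the
neighborhoods of the curves $\Gamma_j$ are disjoint.

\begin{claim}\label{cl:planar}
If $C$ is a component of $M\cap N_\rho$ other than the $C_j(\rho)$, then every
end of $M$ lying in $C$ is planar.
\end{claim}

Let $T_C$ be the restriction of $T$ to $C$. It is area-minimizing in $N_\rho$,
because $\mass(T)=\mass(T_C)+\mass(T-T_C)$. In $N_\rho$, the flat chain
$\partial T_C$ is supported in the union of $\Gamma$ and the countable set of
interior singular points. Hence it is supported in $\Gamma$, and by the
constancy theorem it equals $\sum_j m_j\cur{\Gamma_j}$. But $T_C$ vanishes
near each $q_j$, so every $m_j$ is zero.

Thus Theorem~\ref{th:int} applies to $T_C$ in all of $N_\rho$, including the
points of $\Gamma$. It shows that $\Reg T_C\cap N_{\rho'}$ has finite genus
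for $\rho'<\rho$, and so does its open subset $C\cap N_{\rho'}$. Since
$M\setminus N_{\rho'}$ has finite topology for suitable $\rho'$, the claim
follows.

Now let $e$ be an end different from $e_1,\dots,e_k$. Choose a compact set
$L\subset M$ that separates $e$ from each $e_j$, and choose $\rho$ so that
$N_\rho$ is disjoint from $L$. The connected set $C_j(\rho)$ lies in the
component of $M\setminus L$ that contains $e_j$. Hence $e$ lies in none of
the $C_j(\rho)$, and it is planar by Claim~\ref{cl:planar}.
\end{proof}

All our examples will be of the following kind.

\begin{definition}
Let $\Gamma\subset\C^2$. A \emph{holomorphic curve bounded by $\Gamma$} is a
bounded complex subvariety $M$ of $\C^2\setminus\Gamma$, of pure dimension one
and finite area, such that $\partial\cur M=\cur\Gamma$.
\end{definition}

\begin{lemma}\label{lem:trace}
Let $U,U'\subset\C$ be open and let $L\subset U'$ be compact. Let $R$ be an
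integer rectifiable $2$-current of finite mass in $U\times U'$, supported in
$U\times L$, whose tangent planes are complex lines. Let $\theta$ be its
multiplicity with respect to the complex orientation. Then for almost every
$z$ the function $\theta(z,\cdot)$ has finite support, the functions
$s_m(z)=\sum_w\theta(z,w)w^m$ are integrable, and
\begin{equation}\label{eq:trace}
\int_U s_m\,d\varphi\wedge dz=\partial R\,(w^m\varphi\,dz)
\qquad\text{for }\varphi\in C_c^\infty(U),\ m\ge0.
\end{equation}
\end{lemma}

\begin{proof}
The projection $(z,w)\mapsto z$ is complex linear. The area formula therefore
gives the first two assertions, and it identifies the left side of
\eqref{eq:trace} with $R(w^m d\varphi\wedge dz)$. The form
$d(w^m\varphi\,dz)$ differs from $w^m d\varphi\wedge dz$ by a multiple of
$dw\wedge dz$, which vanishes on complex lines.
\end{proof}

\begin{proposition}\label{prop:unique}
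If $M$ is a holomorphic curve bounded by $\Gamma$, then $T=\cur M$ is the
unique area-minimizing current in $\R^n$ with boundary $\cur\Gamma$.
\end{proposition}

\begin{proof}
Let $\omega$ be the K\"ahler form of $\C^2$, pulled back to $\R^n$ by
orthogonal projection. It is exact. If $\partial T'=\cur\Gamma$, then
Wirtinger's inequality gives $\mass(T')\ge T'(\omega)=T(\omega)=\mass(T)$.

Suppose that equality holds. Then $T'$ lies in $\C^2$ by the convex hull
property, and its tangent planes are complex lines. Apply
Lemma~\ref{lem:trace} to the cycle $R=T-T'$. Each $s_m$ is weakly holomorphic
and compactly supported, so it is zero. By the Vandermonde determinant,
$\theta(z,\cdot)=0$ for almost every $z$. By the area formula, $dz$ vanishes
on almost every tangent plane of $R$. The same holds for $dw$, so $R=0$.
\end{proof}

\section{Flat functions}

In this section we construct the pairs $(f,g)$ to which the sewing principle
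will be applied. Let $K\subset\partial\D$ be a nonempty Carleson set, and put
$d(z)=\dist(z,K)$. The first lemma is known \cite{Car,TW}, and we include its
proof for completeness.

\begin{lemma}\label{lem:flat}
There is a function $h$, holomorphic and nowhere zero in a neighborhood of
$\overline\D\setminus K$, such that for all $m,N\ge0$,
\begin{equation}\label{eq:flat}
|h^{(m)}|\le C_{m,N}\,d^{\,N}\qquad\text{on }\overline\D\setminus K .
\end{equation}
\end{lemma}

\begin{proof}
Take a Whitney partition of $\partial\D\setminus K$ into arcs $J$, with
midpoints $\zeta_J$ and lengths $|J|\le1/2$ satisfying
$c\dist(J,K)\le|J|\le\dist(J,K)$. The Carleson condition gives
$\sum|J|\log(1/|J|)<\infty$. Hence there is a positive nonincreasing function
$\lambda$ on $(0,\infty)$ such that
\[
\sum_J|J|\,\lambda(|J|)<\infty,\qquad
\lim_{t\to0}\frac{\lambda(t)}{\log(1/t)}=\infty .
\]
Define
\[
F(z)=\sum_J\lambda(|J|)\,|J|\,\frac{\zeta_J}{(1+|J|)\zeta_J-z}.
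\]
The poles accumulate only on $K$, so $F$ is holomorphic near
$\overline\D\setminus K$. For $z\in\overline\D$, the denominator has modulus at
least $\max(|J|,|z-\zeta_J|)\ge c\,d(z)$. Therefore
$|F^{(m)}|\le C_m d^{-m-1}$. Moreover,
\begin{equation}\label{eq:re}
\re\frac{\zeta_J}{(1+|J|)\zeta_J-z}\ \ge\
\frac{|J|+1-|z|}{(|J|+|z-\zeta_J|)^2}>0 .
\end{equation}

We claim that $\re F(z)\ge c\,\lambda(Cd)$ when $d=d(z)$ is small. Let
$z^*=z/|z|$. If $1-|z|\le d/2$, then $z^*$ lies in an arc $J$ whose length is
comparable to $d$, and the corresponding term of \eqref{eq:re} gives the
claim. If $1-|z|>d/2$, consider the arcs $J$ that meet the arc of length $d$
centered at $z^*$. They satisfy $|J|\le Cd$ and $|z-\zeta_J|\le Cd$. Their
total length is at least $d$, because $K$ has measure zero. By \eqref{eq:re}
each of them contributes at least $c\,\lambda(Cd)|J|/d$ to $\re F(z)$. This
proves the claim.

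Thus $h=e^{-F}$ is $O(d^N)$ for every $N$. The bounds on the derivatives of
$F$ now give \eqref{eq:flat}.
\end{proof}

\begin{lemma}\label{lem:root}
Let $h$ satisfy the conclusion of Lemma~\ref{lem:flat}. Let $(z_i)$ be a finite
or infinite sequence of distinct points of $\D$ such that
\begin{equation}\label{eq:zeros}
\sum_i(1-|z_i|)<\infty,\qquad d(z_i)\le C(1-|z_i|).
\end{equation}
Let $B$ be the Blaschke product with these zeros, and let $\beta$ be any
continuous square root of $B$ on $\partial\D\setminus K$. Then the functions
\[
f=h^2B,\qquad g=h\beta,
\]
extended by zero on $K$, are smooth on $\overline\D$ and on $\partial\D$
respectively. Furthermore, $g^2=f$ on $\partial\D$ and $g^{-1}(0)=K$.
\end{lemma}

\begin{proof}
The $z_i$ accumulate only on $K$. Hence $B$ extends holomorphically across
$\partial\D\setminus K$, and $|B|=1$ there. For $z\in\overline\D$,
\[
|1-\bar z_iz|\ge\max\big(|z-z_i|,\,1-|z_i|\big)\ge c\,d(z)
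\]
by \eqref{eq:zeros}. So for $l\ge1$ the $l$th derivative of the $i$th Blaschke
factor is at most $C_l(1-|z_i|)\,d^{-l-1}$. The Leibniz rule gives
$|B^{(m)}|\le C_m d^{-2m}$. Since $\beta^2=B$ and $|\beta|=1$, the derivatives
of $\beta$ along the circle are also bounded by powers of $1/d$. By
\eqref{eq:flat}, every derivative of $f$ and of $g$ is $O(d^N)$ for every $N$.
The extensions by zero are therefore smooth.
\end{proof}

\section{Sewing principle at the boundary}\label{sec:sew}

Let $\Omega\subset\C$ be the union of round open disks $D_1,\dots,D_k$ with
disjoint closures. Suppose that we are given:
\begin{itemize}
\item a function $f\in C^\infty(\overline\Omega)$, holomorphic in $\Omega$,
whose zeros in $\Omega$ are simple and which has at least one zero in each
$D_j$;
\item a function $g\in C^\infty(\partial\Omega)$ with $g^2=f$.
\end{itemize}
The set $K=g^{-1}(0)$ is nowhere dense in $\partial\Omega$, since $f$ cannot
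vanish on an arc. The Cauchy integral
\[
u(z)=-\frac1{2\pi i}\int_{\partial\Omega}\frac{g(\zeta)}{\zeta-z}\,d\zeta
\]
defines holomorphic functions $u^+$ on $\Omega$ and $u^-$ on
$\Ch\setminus\overline\Omega$. Both are smooth up to $\partial\Omega$, and the
Plemelj formula gives
\begin{equation}\label{eq:jump}
u^-=u^++g\qquad\text{on }\partial\Omega .
\end{equation}
We define two subsets of $\Ch\times\C$:
\begin{align}
V&=\big\{(z,w):z\in\Omega,\ (w-u^+(z))^2=f(z)\big\}\notag\\
&\qquad\cup\ \big\{(z,u^-(z)):z\in\Ch\setminus(\Omega\cup K)\big\},
\label{eq:V}\\
\Gamma^0&=\big\{(z,\,u^+(z)-g(z)):z\in\partial\Omega\big\}.\notag
\end{align}
The set $\Gamma^0$ is a union of $k$ disjoint smooth Jordan curves. We write
$K^*$ for the set of its points that lie over $K$. Theorem~\ref{thB} is the
case $k=1$ of the following result.

\begin{theorem}[Sewing Theorem]\label{th:sew}
There are $k$ disjoint smooth Jordan curves in $\C^2$, with union $\Gamma$, and
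a holomorphic curve $M$ bounded by $\Gamma$, such that:
\begin{enumerate}[\rm (1)]
\item $M$ is a connected embedded surface homeomorphic to $V$;
\item the pair $(M,\Gamma)$ coincides with $(V,\Gamma^0)$ in a neighborhood of
$K^*$, and every point of $\Gamma\setminus K^*$ is regular;
\item $\cur M$ is the unique area-minimizing current in $\R^n$ with boundary
$\cur\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
\begin{claim}\label{cl:V}
The set $V$ is a connected complex submanifold of $\Ch\times\C$, disjoint from
$\Gamma^0$, and $\overline V=V\cup\Gamma^0$. The set
$N=\overline V\setminus K^*$ is a smooth surface with boundary
$\Gamma^0\setminus K^*$.
\end{claim}

Over $\Omega$, the set $V$ is a smooth complex curve because the zeros of $f$
are simple. Over $\Ch\setminus\overline\Omega$ it is a holomorphic graph.

Let $z_0\in\partial\Omega\setminus K$. Near $z_0$ in $\overline\Omega$, the
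function $f$ has a smooth square root $\eta$ that equals $g$ on
$\partial\Omega$. So there are two disjoint inner sheets $w=u^+\pm\eta$. By
\eqref{eq:jump}, the sheet $w=u^++\eta$ joins the outer sheet $w=u^-$
continuously. By Morera's theorem the two form a single holomorphic graph near
$z_0$. The sheet $w=u^+-\eta$ is smooth up to its boundary, which lies in
$\Gamma^0$.

If instead $z_0\in K$, then all the sheets tend to the point
$(z_0,u^+(z_0))\in K^*$ as $z\to z_0$. Finally, the part of $V$ over each
$D_j$ is connected because it contains a branch point, and it is attached to
the outer sheet. This proves the claim.

\begin{claim}\label{cl:area}
The part of $V$ over any bounded subset of $\C$ has finite area.
\end{claim}

This is clear for the outer sheet. The area of the part over $\Omega$ is
\[
\int_\Omega\Big(2+2|(u^+)'|^2+\frac{|f'|^2}{2|f|}\Big).
\]
For $\delta>0$ we have
\[
\Delta\big(|f|^2+\delta\big)^{1/2}
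=\frac{|f'|^2\,(|f|^2+2\delta)}{(|f|^2+\delta)^{3/2}}
\ge\frac{|f'|^2}{(|f|^2+\delta)^{1/2}} .
\]
Integrating and letting $\delta\to0$, we get
$\int_\Omega|f'|^2/|f|\le\int_{\partial\Omega}|f'|<\infty$. This proves the
claim.

Let $q$ be the only point of $\overline V$ over $z=\infty$. We remove it by
pushing a finger of the boundary past it. Since $N$ is connected, it contains
a smoothly embedded rectangle $[0,2]\times[-1,1]$ that meets $\partial N$
exactly in $\{0\}\times[-1,1]$, and in which $q=(1,0)$. Let $\phi:N\to N$ be a
smooth embedding that compresses each segment $[0,2]\times\{y\}$ toward its
right endpoint. We take $\phi$ to be the identity outside the rectangle and
near its three interior sides, and we require that $q\notin\phi(N)$. Put
\[
M=\phi(V),\qquad \Gamma=\phi(\Gamma^0\setminus K^*)\cup K^* .
\]
The rectangle is compact and disjoint from $K^*$, so nothing has changed near
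$K^*$. Hence $\Gamma$ consists of $k$ disjoint smooth Jordan curves. The set
$M$ is open in $V$ and homeomorphic to $V$. Its closure $M\cup\Gamma$ is
compact and does not contain $q$, so it lies in $\C^2$. This gives (1) and
(2). By Claim~\ref{cl:area}, $M$ has finite area.

The flat cycle $\partial\cur M$ is supported in $\Gamma$. By the constancy
theorem it is a constant multiple of each component of $\Gamma$. Each
component contains an arc along which $M\cup\Gamma$ is a smooth surface with
boundary, so that constant is $1$ for a suitable orientation of $\Gamma$. Thus
$M$ is a holomorphic curve bounded by $\Gamma$, and (3) follows from
Proposition~\ref{prop:unique}.
\end{proof}

\section{Area-minimizing surfaces with smooth boundary in $\R^4$}

We now prescribe the topology of $V$, and then the singular set.

\begin{proof}[Proof of Theorem~\ref{thA}]
Theorem~\ref{th:ends} shows that 1) implies 2). Suppose that $S$ satisfies 2).
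Choose distinct ends $e_1,\dots,e_k$ of $S$ that include all the ends of
infinite genus. Partition $\E(S)$ into open and closed sets
$\E_1,\dots,\E_k$ with $e_j\in\E_j$. Take disks $D_1,\dots,D_k$ as in
Section~\ref{sec:sew}. Choose a Carleson set $K_j\subset\partial D_j$ and a
point $p_j\in K_j$ such that the pair $(K_j,p_j)$ is homeomorphic to
$(\E_j,e_j)$.

Next we choose numbers $N_j$, each of which is odd or infinite.
\begin{itemize}
\item If $S$ has finite genus $G$, we take $N_1=2G+1$ and $N_j=1$ for $j>1$.
\item If $S$ has infinite genus, we take $N_j=\infty$ when $e_j$ has infinite
genus, and $N_j=1$ otherwise.
\end{itemize}

Identify $D_j$ with $\D$ by an affine map. Let $B_j$ be the Blaschke product
whose zeros are the first $N_j$ of the points $(1-2^{-i})p_j$, $i\ge1$. These
points satisfy \eqref{eq:zeros}. The function $B_j$ extends holomorphically
across the arc $\partial D_j\setminus\{p_j\}$, and we let $\beta_j$ be a
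continuous square root of $B_j$ on this whole arc. Let $h_j$ be given by
Lemma~\ref{lem:flat} for $K_j$. By Lemma~\ref{lem:root}, the functions
\[
f=h_j^2B_j\ \text{ on }\overline{D_j},\qquad
g=h_j\beta_j\ \text{ on }\partial D_j
\]
satisfy the hypotheses of the Sewing Theorem. It remains to show that the
surface $V$ in \eqref{eq:V} is homeomorphic to $S$.

Let $O=\Ch\setminus(\Omega\cup\{p_1,\dots,p_k\})$. This is a planar surface
whose boundary consists of the $k$ lines $\partial D_j\setminus\{p_j\}$. Let
\[
W_j=\big\{(z,\xi):z\in\overline{D_j}\setminus\{p_j\},\ \xi^2=B_j(z)\big\}.
\]
This is a connected surface with two boundary lines
$L_j^\pm=\{\xi=\pm\beta_j(z)\}$. Form an open orientable surface $Y$ by gluing
each $L_j^+$ to $\partial D_j\setminus\{p_j\}\subset O$ by means of $z$, and
deleting each $L_j^-$. We regard $F_j=K_j\setminus\{p_j\}$ as a closed subset
of the seam $L_j^+$. Since $h_j$ has no zeros off $K_j$, the formulas
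$w=u^++h_j\xi$ on $W_j$ and $w=u^-$ on $O$ define a homeomorphism
\begin{equation}\label{eq:homeo}
Y\setminus(F_1\cup\dots\cup F_k)\longrightarrow V .
\end{equation}

\begin{claim}\label{cl:Y}
The surface $Y$ has genus $\sum_j(N_j-1)/2$. It has exactly $k$ ends
$y_1,\dots,y_k$, and $y_j$ is planar if and only if $N_j$ is finite. A sequence
in $F_j$ tends to $y_j$ if and only if it tends to $p_j$ in $\partial D_j$.
\end{claim}

Each $W_j$ has genus $(N_j-1)/2$ and is attached to the planar surface $O$
along a single line. This gives the genus of $Y$.

Let $U_j$ be the union of the part of $Y$ over $B(p_j,\delta)$ and a thin
collar of the deleted line $L_j^-$. The sets $U_j$ are disjoint, and the
complement of their union is compact. As $\delta$ and the collars shrink, these
complements exhaust $Y$. So, to count the ends, it is enough to show that the
part of $Y$ over $B(p_j,\delta)$ is connected. There are two cases.

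\smallskip
\noindent{\bf Case 1.} \emph{$N_j=\infty$.} The part over
$D_j\cap B(p_j,\delta)$ is a double cover of a convex domain with infinitely
many branch points. It is connected and has infinite genus, and the outer
sheet is attached to it.

\smallskip
\noindent{\bf Case 2.} \emph{$N_j$ is odd.} For small $\delta$ there are two
inner sheets over $D_j\cap B(p_j,\delta)$, and one outer sheet. The function
$B_j$ has odd winding number on $\partial D_j$, so $\beta_j$ changes sign when
it is continued once around the circle. Hence the two ends of $L_j^+$ lie on
different inner sheets, and the outer sheet is attached to both.

\smallskip
Thus $U_j$ is connected and defines an end $y_j$. It has infinite genus in
Case 1. In Case 2 it lies in $W_j\cup O$ and so has finite genus. The last
assertion of the claim follows from the definition of $U_j$.

By \eqref{eq:homeo}, Claim~\ref{cl:Y} and fact (a) of
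Section~\ref{sec:prelim}, $V$ has the same genus as $S$. Its space of ends is
homeomorphic to $K_1\cup\dots\cup K_k$, with $y_j$ corresponding to $p_j$, and
its ends of infinite genus are the $y_j$ with $N_j=\infty$. By
Theorem~\ref{th:KR}, $V$ is homeomorphic to $S$. The Sewing
Theorem~\ref{th:sew} now gives the required current, whose regular set is $M$.
\end{proof}

For a smooth Jordan curve $\Gamma$, let $A_G(\Gamma)$ be the infimum of the
areas of maps from a compact orientable surface of genus $G$, with one boundary
component, that parametrize $\Gamma$ on the boundary.

\begin{corollary}\label{cor:douglas}
There is a smooth Jordan curve $\Gamma\subset\R^4$ such that, for every $G$,
the number $A_G(\Gamma)$ is strictly larger than the least mass of an integral
current bounded by $\Gamma$.
\end{corollary}

\begin{proof}
Let $M$ be given by Theorem~\ref{thA} with $k=1$ and $S$ of infinite genus,
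and let $T=\cur M$. Then $A_G\ge\mass(T)$ for all $G$. Suppose that equality
holds, with $G$ least possible. Then $G=0$ or $A_G<A_{G-1}$. By Douglas's
theorem (see \cite{Jost}), $A_G$ is attained by a conformal harmonic map
$\Phi:\Sigma\to\R^4$ from a surface of genus $G$, and $\Phi$ is smooth up to
the boundary \cite{Hil}. By Proposition~\ref{prop:unique},
$\Phi_\#\cur\Sigma=T$. Equality holds in Wirtinger's inequality, so $\Phi$ is
holomorphic. Hence $\Phi^{-1}(M)\to M$ is a proper holomorphic map of degree
one, that is, a biholomorphism. This embeds a surface of infinite genus in
$\Sigma$, which is impossible.
\end{proof}

\subsection{The boundary singular set}
We recall the definition from \cite{DDHM}. Let $T$ be an $m$-dimensional
minimizer with smooth boundary. As for $m=2$, a boundary point is regular if
$\spt T$ lies in a smooth $m$-manifold near that point. A singular boundary
point $P$ is of \emph{crossing type} if, in some neighborhood of $P$,
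\[
T=T_1+T_2,\qquad \|T\|=\|T_1\|+\|T_2\|,\qquad\partial T_1=0,
\]
and $P$ is a regular boundary point of $T_2$. Otherwise $P$ is
\emph{genuine}.

\begin{theorem}\label{th:genuine}
Let $K\subset\partial\D$ be a nonempty Carleson set. There is a holomorphic
curve $M$, bounded by a smooth Jordan curve $\Gamma$, and a diffeomorphism
$\partial\D\to\Gamma$ that takes $K$ onto $K^*=\Singb\cur M$. For every
$m\ge2$, the current $\widetilde T=\cur M\times\cur{\R^{m-2}}$ is locally
area-minimizing in $\R^{m+2}$, and every point of $K^*\times\R^{m-2}$ is a
genuine boundary singularity of $\widetilde T$.
\end{theorem}

\begin{proof}
Let $J$ run over the Whitney arcs in the proof of Lemma~\ref{lem:flat}. The
points $z_J=(1-|J|)\zeta_J$ are distinct, they satisfy \eqref{eq:zeros}, and
they accumulate at every point of $K$. Apply Lemma~\ref{lem:root} with these
zeros and any choice of $\beta$, and then apply the Sewing Theorem with
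$\Omega=\D$. The curve $\Gamma$ is parametrized by $\partial\D$ through
$\Gamma^0$ and $\phi$, and its points outside $K^*$ are regular. The current
$\widetilde T$ is calibrated by $\omega\wedge dt_1\wedge\dots\wedge dt_{m-2}$.

Let $P\in K^*$ lie over $p\in K$. For small $\delta$, let $M_\delta$ be the
part of $V$ over $B(p,\delta)$. These sets are the intersections of $M$ with
arbitrarily small neighborhoods of $P$. As in Case 1 above, $M_\delta$ is
connected and has infinite genus.

Suppose that $(P,t)$ is regular for $\widetilde T$, so that
$\spt\widetilde T$ lies in a smooth $m$-manifold near $(P,t)$. The tangent
space of that manifold contains $\{0\}\times\R^{m-2}$. Its slice by
$\R^4\times\{t\}$ is therefore a smooth surface near $P$, and this surface
contains $M_\delta$ for small $\delta$. That is impossible, since $M_\delta$
has infinite genus. So $(P,t)$ is singular.

Suppose that $(P,t)$ is of crossing type, and let $I\subset\R^{m-2}$ be a small
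ball about $t$. The current $T_1$ is carried by the connected manifold
$M_\delta\times I$, so the constancy theorem gives $T_1=a\widetilde T$ near
$(P,t)$ for a constant $a$. Since $\partial T_1=0$, we have $a=0$. Then
$\widetilde T=T_2$ is regular at $(P,t)$, a contradiction.
\end{proof}

To see that the Carleson condition is necessary, we show that every
holomorphic curve has a discriminant that is smooth up to the boundary. This is
the method of Harvey and Lawson \cite{HaL}.

\begin{lemma}\label{lem:local}
Let $M$ be a holomorphic curve bounded by $\Gamma$, and let $P\in\Gamma$. There
are complex affine coordinates $(z,w)$ centered at $P$, and a bidisk
$U\times U'$ about $P$, in which the following hold.
\begin{enumerate}[\rm (1)]
\item $\Gamma$ is a graph $w=\gamma(z)$ over a smooth arc $\sigma$, which
divides $U$ into two parts $U^+$ and $U^-$.
\item Over $U^\pm$, the curve $M$ is the zero set of a monic polynomial
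$P^\pm(z,w)$ in $w$. Its coefficients are holomorphic in $U^\pm$ and smooth up
to $\sigma$, and $P^+=(w-\gamma)P^-$ on $\sigma$.
\item The discriminant $\mathcal D^\pm(z)$ of $P^\pm$ is not identically zero.
Every singular point of $\cur M$ on $\Gamma$ lies over a zero of
$\mathcal D^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compact set $\overline M=M\cup\Gamma$ has finite two-dimensional Hausdorff
measure. By Eilenberg's inequality, almost every complex line through $P$ meets
it in a countable set. Take as the $w$-axis such a line that is not tangent to
$\Gamma$. Choose a small disk $U'$ with $\{0\}\times\partial U'$ disjoint from
$\overline M$. If $U$ is small enough, then (1) holds and
$\overline U\times\partial U'$ is disjoint from $\overline M$. We orient
$\sigma$ by $\Gamma$ and let $U^+$ be on its left.

The projection of $M\cap(U^\pm\times U')$ to $U^\pm$ is proper. So this set is
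the zero set of a monic polynomial $P^\pm$ whose roots are simple for generic
$z$. In particular $\mathcal D^\pm\not\equiv0$. (The discriminant of a
polynomial of degree at most one is taken to be $1$.) Let $s_m$ be the sum of
the $m$th powers of the roots. By \eqref{eq:trace},
\[
\int_U s_m\,d\varphi\wedge dz=\int_\sigma\gamma^m\varphi\,dz .
\]
Let $\chi$ be a cutoff function on $\sigma$ that equals $1$ near $0$. The
Cauchy integral of $\chi\gamma^m$ satisfies the same identity near $0$. Hence,
near $0$,
\begin{equation}\label{eq:sm}
s_m(z)=\frac1{2\pi i}\int_\sigma\frac{\chi\gamma^m}{\zeta-z}\,d\zeta
+(\text{a holomorphic function}).
\end{equation}
After shrinking $U$, it follows that $s_m$ is smooth up to $\sigma$ from each
side, and that its boundary values satisfy $s_m^+-s_m^-=\gamma^m$ for all
$m\ge0$. Newton's identities give (2).

Suppose that $z_0\in\sigma$ and $\mathcal D^+(z_0)\ne0$. Then $\gamma(z_0)$ is
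a simple root of $P^+$, and it is not a root of $P^-$. So near
$(z_0,\gamma(z_0))$ the set $\overline M$ is a single smooth graph over
$U^+\cup\sigma$, and this point is regular.
\end{proof}

We shall use a classical fact. If a function is holomorphic in $U^\pm$,
continuous up to $\sigma$ and not identically zero, then the logarithm of its
modulus is locally integrable on $\sigma$.

\begin{proof}[Proof of Theorem~\ref{thC}]
Let $M$ be a holomorphic curve bounded by a smooth Jordan curve, and apply
Lemma~\ref{lem:local} at a point of $\Singb\cur M$. The function $\mathcal D^+$
is Lipschitz on $\sigma$ and vanishes under the singular points. Hence, for
$z\in\sigma$ near $0$,
\[
|\mathcal D^+(z)|\le C\dist\big((z,\gamma(z)),\,\Singb\cur M\big).
\]
Since $\log|\mathcal D^+|$ is locally integrable, $\Singb\cur M$ is a Carleson
set. Conversely, the empty set is realized by a flat disk, and every other
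Carleson set is realized by Theorem~\ref{th:genuine}. For the last assertion,
take $K$ of dimension one in Theorem~\ref{th:genuine}. Then
$K^*\times\R^{m-2}$ has dimension $m-1$.
\end{proof}

\subsection{Regularity of the boundary}
A function $v$ of one real variable is of class $G^s$ if
$|v^{(l)}|\le A^{l+1}(l!)^s$ for some $A$ and all $l$. A curve is of class
$G^s$ if it has a regular parametrization of class $G^s$. The class $G^1$
consists of the real analytic functions. For $s>1$, the class $G^s$ contains
cutoff functions, and it is closed under products, composition and inversion.

\begin{proof}[Proof of Theorem~\ref{thD}]
Let $s>2$ and $\alpha=1/(s-1)<1$. We take $K=\{1\}$ and
\[
h(z)=\exp\big(-(1-z)^{-\alpha}\big).
\]
This function satisfies \eqref{eq:flat}. Let $B$ be the Blaschke product with
zeros $z_i=1-2^{-i}$, $i\ge1$, and define $f$ and $g$ by
Lemma~\ref{lem:root}. As in the proof of Theorem~\ref{thA}, the surface $V$ has
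infinite genus.

Let $\zeta\in\partial\D\setminus\{1\}$ and $d=|1-\zeta|$. Fix a small constant
$c_0>0$. On the disk $B(\zeta,c_0d)$ we have
$\re(1-z)^{-\alpha}\ge c\,d^{-\alpha}$, because $\alpha<1$. On the same disk,
both $|z-z_i|$ and $|1-z_iz|$ are at least $c(d+2^{-i})$. Therefore
\[
\Big|\frac{B'}{B}\Big|\le C\sum_i\frac{2^{-i}}{(d+2^{-i})^2}\le\frac Cd .
\]
So $\beta$ extends to a holomorphic function on this disk, bounded
independently of $\zeta$. Hence $g$ extends with
$|g|\le C\exp(-c\,d^{-\alpha})$. By the Cauchy estimates, the derivatives of
$g$ along the circle satisfy
\[
|g^{(l)}|\le C\,l!\,(C/d)^l\exp(-c\,d^{-\alpha})
\le A^{l+1}(l!)^{1+1/\alpha}.
\]
Thus $g$ is of class $G^s$. On the circle, $-u^+$ is the part of the Fourier
series of $g$ with nonnegative frequencies. This projection does not increase
the $L^2$ norm of any derivative, so $u^+$ is of class $G^s$, and so is
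$\Gamma^0$. The functions $g$ and $u^+$ are real analytic on
$\partial\D\setminus\{1\}$. Hence $N$ is a real analytic surface with boundary,
and the map $\phi$ in the proof of Theorem~\ref{th:sew} can be chosen of class
$G^s$. This proves the first assertion.

Now let $M$ be a holomorphic curve bounded by a curve $\Gamma$ of class $G^2$,
not necessarily connected. Apply Lemma~\ref{lem:local} at a point
$P\in\Gamma$, with a cutoff function $\chi$ of class $G^2$.

\begin{claim}
The Taylor series of $\mathcal D^\pm$ at $0$ is not zero.
\end{claim}

Integration by parts shows that the $l$th derivative of the Cauchy integral in
\eqref{eq:sm} is the Cauchy integral of $(d/d\zeta)^l(\chi\gamma^m)$. Here
$d/d\zeta=\zeta'(t)^{-1}d/dt$ for a $G^2$ parametrization $\zeta(t)$ of
$\sigma$. The $C^1$ norm of that function is at most $A^{l+1}(l!)^2$, and a
Cauchy integral is bounded by a constant times the $C^1$ norm of its density.
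Thus $|s_m^{(l)}|\le A^{l+1}(l!)^2$ in $U^\pm$ near $0$, for a larger $A$.
Since $\mathcal D^\pm$ is a polynomial in finitely many of the $s_m$, it
satisfies bounds of the same form.

If all the derivatives of $\mathcal D^\pm$ vanished at $0$, Taylor's formula
along $\sigma$ would give
\[
|\mathcal D^\pm(z)|\le\inf_l\,C\,(C|z|)^l\,l!\le C\exp(-c/|z|)
\qquad\text{for }z\in\sigma\text{ near }0 .
\]
Then $\log|\mathcal D^\pm|$ would not be locally integrable on $\sigma$. This
contradiction proves the claim.

By the claim, $\mathcal D^\pm(z)=a^\pm z^{m^\pm}(1+o(1))$ with $a^\pm\ne0$. So,
after shrinking $U$, neither discriminant vanishes except possibly at $0$. Over
$U\setminus\{0\}$, the set $\overline M$ is then a smooth surface with
boundary. It consists of finitely many graphs over $U^+$ and $U^-$, glued along
the two arcs of $\sigma\setminus\{0\}$. Each of its components is therefore a
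sector or a punctured disk.

It follows that the singular points of $\cur M$ accumulate at no point of
$\Gamma$. By compactness there are finitely many of them. Outside small
neighborhoods of these points, $\overline M$ is a compact surface with
boundary. Inside them, $\Reg\cur M$ is a finite union of sectors and punctured
disks. Hence $\Reg\cur M$ has finite topology.
\end{proof}

\begin{remark}
The curves $M$ constructed above can be scaled down and placed in a holomorphic
chart of any K\"ahler manifold of complex dimension at least two, for example
the complex hyperbolic plane. There they minimize area in their homology class,
by Wirtinger's inequality. So every such manifold contains smooth curves that
bound minimizers of all the topological types in Theorem~\ref{thA}.
\end{remark}

\end{document}
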